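\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\begin{document}

\title{Hydrodynamic limit of proliferating Brownian particles\\ with completely local interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian particles which divide, die and exert forces on each other, at the scale where a typical particle has finitely many neighbours. The forces obey the law of action and reaction and a smallness condition of Dobrushin type, but they need not derive from a potential. Neither an explicit invariant measure nor a comparison principle is then available. In every dimension we construct the local steady states of the motion, and we prove that the empirical measure converges to the solution of a quasilinear reaction-diffusion equation whose coefficients are averages in these states. The convergence has a polynomial rate and, after mollification, is uniform in space and time. The proof rests on a gradient estimate for the resolvent of the particle system, valid at every configuration and uniform in the volume.
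\end{abstract}

\section{Introduction}

The Fisher-Kolmogorov-Petrowskii-Piskunov (FKPP) equation
\begin{equation}
\partial_t u=\Delta u+u(1-u) \label{FKPP}
\end{equation}
is the simplest model of cells which move at random and stop dividing when they are crowded. A microscopic counterpart is a system of about $N$ Brownian particles, with empirical measure $S_t^N$, in which a particle at $x$ divides at rate
\begin{equation}
\bigl(1-(\theta_N\ast S_t^N)(x)\bigr)^+,\qquad \theta_N(x)=N^\beta\theta(N^{\beta/d}x). \label{rate}
\end{equation}
Flandoli, Leimbach and Olivera \cite{FLO} proved that, for $0<\beta<1/2$, the function $\theta_N\ast S^N_t$ converges to the solution of (\ref{FKPP}), locally uniformly in space. As long as $\beta<1$, a cell senses a diverging number of other cells. A real cell senses a few neighbours, which is the case $\beta=1$, and it also pushes and pulls them. Deriving a PDE from such a completely local model is the hydrodynamic limit problem. It is pointed out in \cite{FLO} as open for proliferating diffusions.

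The main obstacle comes from the forces. When $\beta=1$, the coefficients of the limit equation are averages over the local steady state of the motion. For forces which derive from a potential this state is a Gibbs measure, and the existing proofs depend on knowing it. Forces between cells are active. They may have a transverse component, or depend on crowding, and there is no reason for a potential to exist. The steady state is then unknown, and it is expected to have long range correlations \cite{GLMS}. Even the fact that it is determined by the density has to be proved.

We solve the problem, in every dimension, for sufficiently weak forces which obey the law of action and reaction. Besides the forces, the particles have a drift and rates of birth and death which depend on their neighbours. These may be of any size and need not be smooth. The limit is
\begin{equation}
\partial_t u=\nabla^2\!:\!\Phi(u)-\operatorname{div}J(u)+R(u),\qquad u|_{t=0}=u_0, \label{PDE}
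\end{equation}
where $\nabla^2\!:\!\Phi=\sum_{a,b}\partial_a\partial_b\Phi_{ab}$. The functions $\Phi$, $J$, $R$ are the steady pressure tensor, current and growth rate. The strength of the forces stays fixed as $N\to\infty$.

The proof uses no reference measure. We study how a time averaged observable responds to the insertion of one particle at a point $y$. By action and reaction, the forces enter this response only through differences between the gradients with respect to two neighbouring particles. Since particles are indistinguishable, such a difference vanishes when the two positions coincide, and so it is controlled by second derivatives. This closes an energy estimate in the variable $y$, which holds at every configuration (Proposition \ref{Bernstein}). The estimate shows that averages over a time $1/\mu$ depend essentially only on the density at scale $\mu^{-1/2}$. An argument in the time frequency variable then carries this information from the microscopic scale to larger ones (Section \ref{sec density}).

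\subsection{Comparison with related problems and results}

The moderate regime $\beta<1$ goes back to Oelschl\"ager \cite{Oel1}, \cite{Oel2}; see \cite{PME} for a recent derivation of the porous medium equation in the whole of this regime. The limit equation there is the mean field one and no steady state enters.

In the local regime, De Masi, Ferrari and Lebowitz \cite{DFL} derived reaction-diffusion equations from lattice systems with stirring. The closest result for diffusions is due to Flandoli and Huang \cite{FH}. They obtain (\ref{FKPP}) for all $\beta\le1$ after removing the positive part in (\ref{rate}), so that the interaction becomes pairwise killing. Their particles move independently. The rate (\ref{rate}) itself, at $\beta=1$, is covered by Corollary \ref{cor} below, and the limit turns out not to be (\ref{FKPP}).

Brownian particles with local potential forces were treated by Varadhan \cite{Va} in dimension one, and under further hypotheses in higher dimension by Olla and Varadhan \cite{OV} and Uchiyama \cite{Uc}. These works use the entropy methods of \cite{GPV}, \cite{Yau}, which start from the Gibbs measures. So do, in a different way, the quantitative results of \cite{FGW}. Unknown invariant measures have been handled for attractive lattice systems, in the Euler scale, by comparison arguments \cite{BGRS}. Formal derivations of hydrodynamics without Gibbs states are given in \cite{ELS}. To our knowledge, no hydrodynamic limit has been proved before for locally interacting Brownian particles with neither explicit invariant measures nor monotonicity.

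Several of our tools have ancestors. Fritz \cite{Fr} derived hydrodynamics for Ginzburg-Landau lattice models from the resolvent equation and from estimates on the dependence on the initial state. A related stability approach to zero range processes is in \cite{MMM}. Differentiating the generator and applying the maximum principle to a quadratic quantity is Bernstein's method, familiar in probability from \cite{BE} and \cite{HS}. Lemma \ref{averages} is a variant of the inequalities of Maxwell and Woodroofe \cite{MW} and Peligrad and Utev \cite{PU}.

Our result has limits. Condition (A2) below requires the forces to be weak and also to saturate at high density, which excludes unscreened pair forces. We work on a torus. Our death rates are bounded, unlike those of \cite{FH}. The exponent in the rate of convergence is not optimized.

\subsection{The microscopic model}

We measure lengths in units of the interaction range. Let $\T_L=\R^d/L\mathbb{Z}^d$ and $N=L^d$, with $L$ large. A configuration is a finite sum $\xi=\sum_i\delta_{x_i}$, and $|\xi|$ is its number of particles. We write $\xi+y$ and $\xi-x_i$ for the addition and removal of a particle, $\xi^x$ for the configuration seen from $x$, and
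\[
D_yF(\xi)=F(\xi+y)-F(\xi).
\]
Let $K(x,x',\xi)\in\R^d$ be the force exerted on a particle at $x$ by a particle at $x'$, when the remaining particles form the configuration $\xi$. Let $v(x,\xi)\in\R^d$ and $\lambda^\pm(x,\xi)\ge0$ be further local functions. We abbreviate
\[
K_{ij}=K(x_i,x_j,\xi-x_i-x_j),\quad b_i=\sum_{j\ne i}K_{ij},\quad v_i=v(x_i,\xi-x_i),\quad \lambda_i^\pm=\lambda^\pm(x_i,\xi-x_i).
\]
The particles move on $\T_L$ according to
\begin{equation}
dX_i=b_i\,dt+L^{-1}v_i\,dt+\sqrt2\,dB_i, \label{SDE}
\end{equation}
with independent Brownian motions $B_i$. Particle $i$ splits into two, at its current position, at rate $L^{-2}\lambda_i^+$, and it dies at rate $L^{-2}\lambda_i^-$. The configuration at time $t$ is $\xi_t$. The empirical measure, on the unit torus $\T_1$, is
\[
S_t^N=\frac1N\sum_i\delta_{X_i(L^2t)/L}.
\]
In macroscopic units the interaction range is $N^{-1/d}$, that is, $\beta=1$.

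We call \emph{conservative system} the one with $v=0$ and $\lambda^\pm=0$. For $n$ particles it is an elliptic diffusion on $\T_L^n$. It has a unique invariant probability $\pi_{n,L}$, which is translation invariant.

\subsection{Assumptions and main results}

Let $k=\lfloor d/2\rfloor+1$. The functions $K,v,\lambda^\pm$ are defined on $\R^d$, do not depend on $L$, and are invariant under translations. They satisfy the following conditions, with constants $\alpha$ and $\Lambda$.

\begin{itemize}
\item[(A1)] $K$ is smooth in all positions and $K(x,x',\xi)=-K(x',x,\xi)$. Moreover $K(x,x',\xi)=0$ if $|x-x'|\ge1$, and $D_yK(x,x',\xi)=0$ if $|y-x|\ge1$.
\item[(A2)] For every $\xi$, every $y$ and every multi-index $|a|\le k$,
\[
\sum_i\bigl|\partial_y^aK(y,x_i,\xi-x_i)\bigr|+\sum_{i\ne j}\bigl|\partial_y^aD_yK(x_i,x_j,\xi-x_i-x_j)\bigr|\le\alpha .
\]
\item[(A3)] Each $w\in\{v,\lambda^+,\lambda^-\}$ is measurable, $|w|\le\Lambda$, $D_yw(x,\xi)=0$ if $|y-x|\ge1$, and $\sum_i|D_yw(x_i,\xi-x_i)|\le\Lambda$.
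\end{itemize}
Condition (A2) bounds the total change in the forces caused by one extra particle. Examples, with an arbitrary odd force profile, are given in the Appendix.

A \emph{local observable} of range $r$ is a measurable function $f$ of the configuration, zero on the empty one,such that $D_yf=0$ for $|y|\ge r$ and $[f]:=\sup_{y,\xi}|D_yf(\xi)|<\infty$. We set
\[
\gamma=\frac1{4d(d+1)}.
\]
In the two theorems below, $\alpha_0>0$ is a constant which depends only on $d$.

\begin{theorem}\label{Thm steady}
Assume (A1) and (A2) with $\alpha\le\alpha_0$. For each local observable $f$ there is a function $\rho\mapsto\langle f\rangle_\rho$ on $[0,\infty)$, zero at the origin and with Lipschitz constant at most $C[f]$, such that, for all large $L$ and all $n$,
\[
\bigl|\pi_{n,L}(f)-\langle f\rangle_{n/N}\bigr|\le C[f]\,(1+n/N)^2N^{-\gamma}.
\]
The constant $C$ depends only on $d$ and on the range of $f$.
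\end{theorem}

As shown in Section \ref{sec equation}, it follows that the limits
\begin{equation}
\begin{gathered}
\Phi(\rho)=\rho I+\lim\frac1{2N}\pi_{n,L}\Bigl(\sum_{i\ne j}K_{ij}\otimes(x_i-x_j)\Bigr),\\
J(\rho)=\lim\frac1N\pi_{n,L}\Bigl(\sum_iv_i\Bigr),\qquad
R(\rho)=\lim\frac1N\pi_{n,L}\Bigl(\sum_i(\lambda_i^+-\lambda_i^-)\Bigr)
\end{gathered}\label{coefficients}
\end{equation}
exist as $L\to\infty$ and $n/N\to\rho$. They are Lipschitz functions and $|\Phi'-I|\le1/4$. For a H\"older continuous $u_0\ge0$ on $\T_1$, equation (\ref{PDE}) has a unique weak solution $u$, and it is continuous (Lemma \ref{lemma PDE}).

Fix an even probability density $\chi\in C_c^\infty(B(0,1))$, let $\chi_L=L^d\chi(L\,\cdot)$, and measure the initial error by
\[
\epsilon_N^2=E\|\chi_L\ast(S_0^N-u_0)\|^2_{H^{-1}(\T_1)}.
\]
Nothing else is required of the initial law, which may be deterministic. For $\lfloor N\int u_0\rfloor$ independent particles with density proportional to $u_0$, each Fourier coefficient has variance $O(1/N)$, and $\epsilon_N^2=O(1/L)$.

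\begin{theorem}\label{Thm main}
Assume (A1)--(A3) with $\alpha\le\alpha_0$ and any $\Lambda<\infty$. Let $u_0\ge0$ be H\"older continuous, let $\epsilon_N\le1$, and fix $T>0$. For all large $L$, with constants $C'$ independent of $L$, the following hold.
\begin{itemize}
\item[(i)] $\displaystyle E\sup_{t\le T}\|S_t^N-u_t\|_{H^{-k-2}(\T_1)}\le C'(N^{-\gamma}+\epsilon_N)^{2/3}$.
\item[(ii)] For each local observable $f$ and each $\phi\in C_c^1((0,T)\times\T_1)$,
\[
E\Bigl|\int_0^T\!\!\int_{\T_1}\phi(t,x)\Bigl(f\bigl(\xi_{L^2t}^{Lx}\bigr)-\langle f\rangle_{u(t,x)}\Bigr)dx\,dt\Bigr|\le C'(N^{-\gamma}+\epsilon_N).
\]
\item[(iii)] Suppose $\epsilon_N=O(N^{-\gamma})$. Let $\vartheta_N=N^{\beta'}\vartheta(N^{\beta'/d}\,\cdot)$, where $\vartheta\in C_c^\infty(\R^d)$ is a probability density. There is $\beta_0(d)>0$ such that, for $0<\beta'<\beta_0(d)$,
\[
E\sup_{t\le T}\sup_{x\in\T_1}\bigl|(\vartheta_N\ast S_t^N)(x)-u(t,x)\bigr|\longrightarrow0 .
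\]
\end{itemize}
\end{theorem}

In the absence of forces the coefficients are explicit. Let $\Pi_w$ denote a Poisson point process of intensity $w$.

\begin{corollary}\label{cor}
Let $\theta\ge0$ be continuous and supported in $B(0,1)$, with $0<\theta(0)<1$. For Brownian particles on the torus which divide at the rate (\ref{rate}) with $\beta=1$, Theorem \ref{Thm main} holds with the limit equation
\[
\partial_tu=\Delta u+R(u),\qquad R(\rho)=\rho\,E\bigl(1-\theta(0)-\langle\Pi_\rho,\theta\rangle\bigr)^+ .
\]
Here $R(\rho)>0$ for all $\rho>0$, so the saturation threshold of (\ref{FKPP}) disappears.
\end{corollary}

\section{Preparation}

From now on $C$ denotes constants which depend only on $d$ and on the range of the observable at hand. Constants $C'$ may also depend on $\Lambda$, $u_0$, $T$ and the test functions. The number $\alpha_0\le1$ will be decreased finitely many times. Vector and matrix valued observables are treated entry by entry.

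\subsection{Sobolev spaces and useful inequalities}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the pairing of $L^2(\T_L)$, $|y|$ for the distance to the origin in $\T_L$, and $p\in(2\pi/L)\mathbb{Z}^d$ for the Fourier variable. Let $\|\psi\|_{H^k}^2=\langle\psi,(1-\Delta)^k\psi\rangle$. For $\mu>0$ put
\[
\|\psi\|_{V_\mu}^2=\|\psi\|_{H^k}^2+\mu^{-1}\|\nabla\psi\|_{H^k}^2,\qquad
\|w\|_{(\mu)}^2=\langle w,\mu(\mu-\Delta)^{-1}w\rangle .
\]
The norm $\|\cdot\|_{(\mu)}$ discounts oscillations on scales below $\mu^{-1/2}$. The square of the dual norm $\|\cdot\|_{V_\mu'}$ has Fourier weight $\mu(\mu+|p|^2)^{-1}(1+|p|^2)^{-k}$.

\begin{lemma}\label{useful}
Let $\xi$ be a configuration, $h=\chi\ast\xi$, $w\in L^2$, $0<a\le1$ and $L^{-2}\le\mu\le1$. Then
\begin{gather}
\|e^{-a|\cdot|}\ast\xi\|\le Ca^{-d}\|h\|,\qquad |\xi|^{1/2}+\|\xi\|_{H^{-k}}\le C\|h\|,\label{u1}\\
\|\delta_0\|_{V_\mu'}+\|\chi\|_{(\mu)}\le C\mu^{1/4},\label{u2}\\
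\|\xi-w\|_{V_\mu'}\le2\|h-\chi\ast w\|_{(\mu)}+C\sqrt\mu\,(\|h\|+\|w\|).\label{u3}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from $e^{-a|\cdot|}\le e\,\chi\ast e^{-a|\cdot|}$ and Young's inequality. Since $\chi\ge0$, we have $\|h\|^2\ge|\xi|\|\chi\|^2$. If $\bar\phi(z)$ is the norm of $\phi$ in $H^k(B(z,2))$, the Sobolev embedding gives $|\phi|\le C\chi\ast\bar\phi$. Hence $|\langle\xi,\phi\rangle|\le C\|h\|\|\phi\|_{H^k}$, and (\ref{u1}) is proved.

The number $\|\delta_0\|_{V_\mu'}^2$ is $N^{-1}$ times the sum of the Fourier weights. The mode $p=0$ contributes $1/N\le\sqrt\mu$. For $d=1$, compare the other modes with $\int\mu(\mu+p^2)^{-1}dp=\pi\sqrt\mu$. For $d\ge2$, use $\mu/(\mu+|p|^2)\le\sqrt\mu/|p|$ and $2k>d$. The bound on $\chi$ follows from the decay of $\hat\chi$.

For (\ref{u3}), use $\hat\chi(p)\ge\cos1>1/2$ when $|p|\le1$. When $|p|>1$ the weight is at most $\mu(1+|p|^2)^{-k}$, and (\ref{u1}) applies.
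\end{proof}

To a function $f$ of the configuration we associate the field $\mathbf f(\xi):x\mapsto f(\xi^x)$. A local observable of range $r$ satisfies $|f(\xi)|\le[f]\,\xi(B(0,r))$. By (\ref{u1}),
\begin{equation}
\|\mathbf f(\xi)\|\le C[f]\|h\|.\label{field}
\end{equation}

\subsection{Equation for the empirical measure and total mass}\label{sec equation}

Introduce the observables
\begin{gather*}
\mathsf s(\xi)=\frac12\sum_{i\ne j}K_{ij}\otimes(x_i-x_j)\int_0^1\chi\bigl(x_j+t(x_i-x_j)\bigr)dt,\\
\mathsf j(\xi)=\sum_i\chi(x_i)v_i,\qquad \mathsf g(\xi)=\sum_i\chi(x_i)(\lambda_i^+-\lambda_i^-).
\end{gather*}
The first one is the Irving-Kirkwood stress. By (A1)--(A3) they are local, of range $3$, with
\[
[\mathsf s]\le C\alpha,\qquad[\mathsf j]+[\mathsf g]\le C\Lambda .
\]
By translation invariance, (\ref{coefficients}) reads $\Phi(\rho)=\rho I+\langle\mathsf s\rangle_\rho$, $J(\rho)=\langle\mathsf j\rangle_\rho$ and $R(\rho)=\langle\mathsf g\rangle_\rho$.

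Action and reaction gives
\begin{equation}
\sum_ib_i\cdot\nabla\phi(x_i)=\frac12\sum_{i\ne j}K_{ij}\cdot\bigl(\nabla\phi(x_i)-\nabla\phi(x_j)\bigr).\label{virial}
\end{equation}
By It\^o's formula, the mollified empirical measure $h_t=\chi\ast\xi_t$ therefore solves
\begin{equation}
dh_t=\bigl(\Delta h_t+\nabla^2\!:\!\mathbf s(\xi_t)+\mathcal B(\mathbf j(\xi_t),\mathbf g(\xi_t))\bigr)dt+dM_t,\label{eq h}
\end{equation}
where $\mathcal B(Y',Y'')=-L^{-1}\operatorname{div}Y'+L^{-2}Y''$. The martingale $M$ collects the Brownian terms and the compensated jumps. Its Fourier coefficients $\hat M(p)=\int e^{-ip\cdot x}M(x)dx$ satisfy
\begin{equation}
d\langle\hat M(p)\rangle_t\le2|\hat\chi(p)|^2\bigl(|p|^2+\Lambda L^{-2}\bigr)|\xi_t|\,dt.\label{QV}
\end{equation}
The number of particles is dominated by a Yule process of rate $\Lambda L^{-2}$. Hence
\begin{equation}
E|\xi_t|\le e^{\Lambda t/L^2}E|\xi_0|,\qquad E\sup_{s\le t}|\xi_s|^2\le2e^{2\Lambda t/L^2}E|\xi_0|^2.\label{mass}
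\end{equation}

\section{Main estimates on the resolvent}

This section concerns the conservative system. Its generator, semigroup and normalized resolvent are
\[
\cL=\sum_i(\Delta_i+b_i\cdot\nabla_i),\qquad P_t=e^{t\cL},\qquad U_\mu=\mu\int_0^\infty e^{-\mu t}P_t\,dt.
\]
A function of the configuration is called smooth if it is smooth on each $\T_L^n$. By (A1) and (A2), $|b_i|\le\alpha$ and
\begin{equation}
\sum_i|\partial_y^aD_yb_i|\le\alpha\quad(|a|\le k),\qquad D_yb_i=0\quad\text{if }|y-x_i|\ge1.\label{Db}
\end{equation}
The total force vanishes both in $\xi$ and in $\xi+y$. So the force on the inserted particle is $-\sum_iD_yb_i(\xi)$. For smooth $F$ and $\psi(y,\xi)=D_yF(\xi)$ we obtain the basic identity
\begin{equation}
D_y\cL F=\Delta_y\psi+\cL\psi+\sigma_F,\qquad
\sigma_F(y,\xi)=\sum_iD_yb_i(\xi)\cdot(\nabla_i-\nabla_y)F(\xi+y).\label{commutation}
\end{equation}
In the term $\cL\psi$ the generator acts on $\xi$, and its coefficients do not depend on $y$.

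We first show that one unit of time regularizes a local observable, uniformly in the number of particles.

\begin{lemma}\label{smoothing}
For a local observable $f$, $0<t\le1$ and $|a|\le k$,
\[
|D_yP_tf(\xi)|+\sqrt t\,|\nabla_yD_yP_tf(\xi)|+|\partial_y^aD_yP_1f(\xi)|\le C[f]e^{-|y|}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Fix $n=|\xi|$ and let $F_t=P_tf$. Let $q(t)$ be the supremum of $e^{|x_i|}|\nabla_iF_t|$ over all configurations of $n+1$ particles and all $i$. By parabolic regularity on $\T_L^{n+1}$, the number $q^*=\sup_{t\le1}\sqrt t\,q(t)$ is finite. By (\ref{Db}), $|\sigma_{F_t}(y,\xi)|\le4\alpha q(t)e^{-|y|}$. Identity (\ref{commutation}) gives
\[
DF_t=e^{t\Delta}P_tDf+\int_0^te^{(t-s)\Delta}P_{t-s}\,\sigma_{F_s}\,ds,
\]
where the heat semigroup acts on $y$ and $P$ acts on $\xi$. If $|\phi|\le e^{-|\cdot|}$ and $t\le1$, then $|e^{t\Delta}\phi|+\sqrt t\,|\nabla e^{t\Delta}\phi|\le Ce^{-|\cdot|}$. Any particle can play the role of $y$, so
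\[
q(t)\le C[f]t^{-1/2}+C\alpha\int_0^t(t-s)^{-1/2}q(s)\,ds,
\]
where the second constant depends only on $d$. For small $\alpha$ this gives $q^*\le C[f]$. The first two bounds follow.

\textbf{Step 2.} Let $X_s=(Y_s,\xi_s)$ be the system of $n+1$ particles started from $(y,\xi)$. For $|z|\le1$ and $s\le1/2$, put $X_s^z=(Y_s+(1-2s)z,\xi_s)$ and $w_s^z=b(X_s^z)-b(X_s)+(2z,0)$. Let $\mathcal Z^z$ be the exponential martingale of $2^{-1/2}\int w^z\cdot dB$. By Girsanov's theorem, under the density $\mathcal Z^z$ the process $X^z$ is the system started from $(y+z,\xi)$. Moreover $X^z_{1/2}=X_{1/2}$, and $F_{1-s}(X_s)$ is a martingale. Therefore
\[
F_1\bigl(\xi+(y+z)\bigr)=E\bigl[\mathcal Z^z_{1/2}F_{1/2}(X_{1/2})\bigr]
=F_1(\xi+y)+E\int_0^{1/2}\mathcal Z_s^z\,w_s^z\cdot\nabla F_{1-s}(X_s)\,ds .
\]
We differentiate up to $k$ times at $z=0$. By (\ref{Db}), the sum over all particles of the components of $\partial_z^aw_s^z$, in absolute value, is at most $C$. Only particles within distance $2$ of $Y_s$ contribute. Step 1 then gives $|\partial_z^aw_s^z\cdot\nabla F_{1-s}(X_s)|\le C[f]e^{-|Y_s|}$.

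The derivatives of $\mathcal Z_s^z$ at $z=0$ are polynomials in bounded variables and in martingales with quadratic variation at most $C$. So they are bounded by $C$ in $L^2$. Finally $Ee^{-2|Y_s|}\le Ce^{-2|y|}$, since the drift of $Y$ is bounded. The Cauchy-Schwarz inequality gives the third bound.
\end{proof}

The next estimate is the core of the paper. Let $L^{-2}\le\mu\le1$. We use either the weight $\omega=1$ or the weight
\begin{equation}
\omega(y)=\sum_{m\in\mathbb{Z}^d}\exp\Bigl(-\eta\sqrt{1+\mu|y+Lm|^2}\Bigr),\label{weight}
\end{equation}
with the Euclidean norm in the exponent. The constant $\eta\in(0,1/2]$ depends only on $d$ and is fixed in the proof. Both weights satisfy $|\partial^a\omega|\le C\eta\mu^{|a|/2}\omega$ for $1\le|a|\le k+2$, with $C$ independent of $\eta$. Once $\eta$ is fixed, (\ref{weight}) is comparable to $e^{-\eta\sqrt\mu|y|}$.

\begin{proposition}\label{Bernstein}
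For every smooth $F$ and every $n\ge0$,
\[
\sup_{|\xi|=n}\bigl\|\omega^{-1}DU_\mu F(\xi)\bigr\|_{V_\mu}\le2\sup_{|\xi|=n}\bigl\|\omega^{-1}DF(\xi)\bigr\|_{H^k},
\]
where the norms are taken in the position $y$ of the inserted particle.
\end{proposition}

\begin{proof}
The function $G=U_\mu F$ is smooth by elliptic regularity. Put $\psi=DG$ and $\tilde\psi=\psi/\omega$. Derivatives without an index refer to $y$. Define the following functions of $\xi$:
\begin{align*}
\mathcal E&=\mu\|\tilde\psi\|_{H^k}^2+\|\nabla\tilde\psi\|_{H^k}^2,\\
A^2&=\|(\mu-\Delta)\tilde\psi\|_{H^k}^2=\mu^2\|\tilde\psi\|_{H^k}^2+2\mu\|\nabla\tilde\psi\|_{H^k}^2+\|\nabla^2\tilde\psi\|_{H^k}^2,\\
B^2&=\sum_i\bigl(\mu\|\nabla_i\tilde\psi\|_{H^k}^2+\|\nabla\nabla_i\tilde\psi\|_{H^k}^2\bigr).
\end{align*}

\textbf{Step 1.} We claim that, at every configuration,
\begin{equation}
\|\sigma_G/\omega\|_{H^k}\le C\alpha(A+B).\label{sigma}
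\end{equation}
Let $\Gamma_i(y)=(\nabla_i-\nabla_y)G(\xi+y)$. Since $G$ is symmetric in the particles,
\[
\Gamma_i(x_i)=0,\qquad\text{and moreover}\qquad\nabla\Gamma_i=\nabla\nabla_i\psi-\nabla^2\psi .
\]
Put
\[
Q(y)=\sum_{|a|\le k}\Bigl(|\partial^a\nabla^2\psi(y)|^2+\sum_i|\partial^a\nabla\nabla_i\psi(y)|^2\Bigr).
\]
The Leibniz rule and the bounds on $\partial^a\omega$ give $\int\omega^{-2}Q\le C(A^2+B^2)$. For $1\le|a|\le k$ we have $|\partial^a\Gamma_i|^2\le CQ$. By the Poincar\'e and Sobolev inequalities, the oscillation of $\Gamma_i$ on $B(x_i,1)$ is at most $C\|\nabla\Gamma_i\|_{H^k(B(x_i,1))}$. As $\Gamma_i$ vanishes at the centre of this ball,
\[
|\Gamma_i(y)|^2\le C\int_{B(y,2)}Q\qquad\text{for }|y-x_i|\le1 .
\]
These bounds do not depend on $i$. From $\sigma_G=\sum_iD_yb_i\cdot\Gamma_i$ and (\ref{Db}) we get
\[
|\partial^a\sigma_G(y)|^2\le C\alpha^2\Bigl(Q(y)+\int_{B(y,2)}Q\Bigr),\qquad|a|\le k .
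\]
The values of $\omega$ on a ball of radius $2$ are comparable. Dividing by $\omega^2$ and integrating proves (\ref{sigma}).

\textbf{Step 2.} Apply $D_y$ to $(\mu-\cL)G=\mu F$, use (\ref{commutation}) and divide by $\omega$:
\[
(\mu-\Delta)\tilde\psi-\cL\tilde\psi=\omega^{-1}\bigl(\sigma_G+2\nabla\omega\cdot\nabla\tilde\psi+\tilde\psi\Delta\omega+\mu DF\bigr).
\]
The two terms containing derivatives of $\omega$ have $H^k$ norm at most $C\eta A$. Because the coefficients of $\cL$ do not depend on $y$,
\[
\tfrac12\cL\mathcal E=\bigl\langle(\mu-\Delta)\tilde\psi,\cL\tilde\psi\bigr\rangle_{H^k}+B^2 .
\]
Take the $H^k$ product of the equation with $(\mu-\Delta)\tilde\psi$. By (\ref{sigma}),
\[
A^2+B^2-\tfrac12\cL\mathcal E\le C(\alpha+\eta)(A^2+B^2)+\mu A\|DF/\omega\|_{H^k}.
\]
Choose $\eta$ and $\alpha_0$ with $C(\alpha_0+\eta)\le1/2$. At a maximum point of $\mathcal E$ on $\T_L^n$ we have $\cL\mathcal E\le0$, hence $A\le2\mu\|DF/\omega\|_{H^k}$ there. Since $\mu^2\|\tilde\psi\|_{V_\mu}^2=\mu\mathcal E\le A^2$, the proposition follows.
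\end{proof}

We use this to compare an arbitrary configuration with a Poisson one. For a local observable $f$ and $0\le w\in L^2(\T_L)$, define the field
\[
\mathcal P_\mu^f(w)=E\bigl[U_\mu\mathbf f(\Pi_w)\bigr].
\]
For a constant intensity $\rho$ this field is a constant, which we denote by $\varphi^f_{\mu,L}(\rho)$. We recall the interpolation formula
\begin{equation}
EG(\Pi_w)-EG(\Pi_{w'})=\int_0^1E\bigl\langle w-w',DG(\Pi_{sw+(1-s)w'})\bigr\rangle\,ds,\label{Poisson}
\end{equation}
valid when $DG$ is bounded. It is obtained by differentiating the series which defines the Poisson expectation.

\begin{proposition}\label{one block}
Let $L^{-2}\le\mu\le1$. For every configuration $\xi$, with $h=\chi\ast\xi$, and all intensities $w,w'\in L^2$,
\begin{gather}
|D_yU_\mu f(\xi)|+|\nabla_yD_yU_\mu f(\xi)|\le C[f]e^{-\eta\sqrt\mu|y|},\label{local}\\
\|\mathcal P^f_\mu(w)-\mathcal P^f_\mu(w')\|\le C[f]\|w-w'\|,\label{Lip}\\
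\|U_\mu\mathbf f(\xi)-\mathcal P^f_\mu(w)\|\le C[f]\Bigl(\|h-\chi\ast w\|_{(\mu)}+\mu^{1/4}(\|h\|+\|w\|)\Bigr).\label{compare}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Split
\[
U_\mu f=f_0+e^{-\mu}U_\mu P_1f,\qquad f_0=\mu\int_0^1e^{-\mu t}P_tf\,dt .
\]
Lemma \ref{smoothing} gives $|D_yf_0|+|\nabla_yD_yf_0|\le C\mu[f]e^{-|y|}$. Apply Proposition \ref{Bernstein} to $P_1f$ with the weight (\ref{weight}). Since $\mu\le1$, the norm of $V_\mu$ dominates that of $H^{k+1}$, hence that of $C^1$. This proves (\ref{local}).

Let $\|\phi\|=1$ and $F=P_1\langle\phi,\mathbf f\rangle$. By Lemma \ref{smoothing} and translation invariance, $|\partial^aDF|\le C[f]\,|\phi|\ast e^{-|\cdot|}$ for $|a|\le k$. Proposition \ref{Bernstein} with $\omega=1$ shows that $G=U_\mu F$ satisfies
\begin{equation}
\sup_\xi\|DG(\xi)\|_{V_\mu}\le C[f].\label{DG}
\end{equation}
Also $\|D\langle\phi,\mathbf f_0\rangle\|\le C[f]$. Now (\ref{Lip}) follows from (\ref{Poisson}).

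\textbf{Step 2.} By (\ref{u1}), $f_0$ contributes at most $C\mu[f](\|h\|+\|w\|)$ to the left side of (\ref{compare}). It remains to bound $G(\xi)-EG(\Pi_w)$ uniformly in $\phi$.

Remove each particle of $\xi$ independently with probability $s\in(0,1)$, and let $\zeta_s$ be the removed part. Put $\xi(s)=\xi-\zeta_s+\Pi_{sw}$, with an independent Poisson process. Then
\begin{align*}
\frac d{ds}EG(\xi(s))&=E\langle w,DG(\xi(s))\rangle-\sum_iE\bigl[D_{x_i}G(\xi(s))\,\big|\,i\text{ is removed}\bigr]\\
&=E\bigl\langle w-s^{-1}\zeta_s,\,DG(\xi(s))\bigr\rangle .
\end{align*}
In the last expression $DG$ is evaluated at a single configuration, so (\ref{DG}) applies. By independence, $E\|s^{-1}\zeta_s-\xi\|_{V_\mu'}^2\le s^{-1}|\xi|\,\|\delta_0\|_{V_\mu'}^2$. Integration in $s$ gives
\[
|G(\xi)-EG(\Pi_w)|\le C[f]\Bigl(\|\xi-w\|_{V_\mu'}+2|\xi|^{1/2}\|\delta_0\|_{V_\mu'}\Bigr).
\]
We conclude by Lemma \ref{useful}.
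\end{proof}

\section{Main estimate on the mollified empirical measure}\label{sec density}

We shall subtract from (\ref{eq h}) the equation of a deterministic profile. The difference $W$ solves
\begin{equation}
dW_t=\bigl(\Delta W_t+\nabla^2\!:\!Z_t+\mathcal BY_t\bigr)dt+dM_t,\label{eq W}
\end{equation}
with adapted fields $Z$ and $Y$. These fields are not small. Proposition \ref{one block} only controls the conditional expectations of their time averages. In this section we show that this is enough.

Set
\[
\mu_L=L^{-1/(d+1)},\qquad\kappa=\kappa_0L^{-2},
\]
so that $\mu_L^{1/4}=N^{-\gamma}$. We consider two cases. For the full system we assume $\kappa_0\ge1+2\Lambda$. For the conservative system we take $\Lambda=0$ and $Y=0$, and any $\kappa_0>0$ is allowed. In both cases $L$ is so large that $2\kappa\le\mu_L\le1/2$. For an $L^2(\T_L)$-valued process $X$, define
\[
\tn{X}^2=\frac\kappa N\,E\int_0^\infty e^{-2\kappa t}\|X_t\|^2dt,\qquad
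\cA_\mu X_t=E\Bigl[\mu\int_0^\infty e^{-\mu r}X_{t+r}\,dr\,\Big|\,\mathcal F_t\Bigr].
\]
Let $\tn{X}_\mu$ be the same norm with $\|\cdot\|_{(\mu)}$ in place of $\|\cdot\|$. Since $\tn{X_{\cdot+r}}\le e^{\kappa r}\tn X$,
\begin{equation}
\tn{\cA_\mu X}\le2\tn X\qquad\text{for }\mu\ge\mu_L.\label{A bounded}
\end{equation}
Fix $\epsilon\ge0$ and put
\[
\ell(\mu)=\mu^{1/4}+\epsilon,\qquad
\cN(X)=\tn X+\sup_{\mu_L\le\mu\le1}\frac{\tn{\cA_\mu X}}{\ell(\mu)}.
\]
Finally let $\tilde X_t=1_{t\ge0}\,e^{-\kappa t}X_t$, and define
\[
m_X(d\tau)=\frac\kappa{2\pi N}E\Bigl\|\int_\R e^{-i\tau t}\tilde X_t\,dt\Bigr\|^2d\tau,\qquad
q_X(\nu)^2=\int\frac{\nu^2}{\nu^2+\tau^2}\,m_X(d\tau).
\]
The measure $m_X$ has total mass $\tn X^2$. The number $q_X(\nu)$ measures the pathwise average of $X$ over a time $1/\nu$.

\begin{lemma}\label{averages}
If $X$ is adapted and $\tn X<\infty$, then $q_X(\nu)\le C\cN(X)\ell(\nu)$ for all $\nu\ge\mu_L$.
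\end{lemma}

\begin{proof}
Write $q=q_X$. For $\nu\ge1/2$ it suffices to note that $q\le\tn X$. Let $\mu_L\le\nu\le1/2$ and $X\ne0$, so that $q$ is smooth and positive. Consider the past and future averages
\[
X_t^-=\nu\int_0^\infty e^{-\nu r}\tilde X_{t-r}\,dr,\qquad X_t^+=\nu\int_0^\infty e^{-\nu r}\tilde X_{t+r}\,dr .
\]
Their Fourier multipliers are $\nu/(\nu+i\tau)$ and $\nu/(\nu-i\tau)$. By Plancherel's theorem, $\frac\kappa NE\int\|X_t^-\|^2dt=q(\nu)^2$ and
\[
\frac\kappa NE\int_\R\langle X_t^-,X_t^+\rangle\,dt=\int\frac{\nu^2(\nu^2-\tau^2)}{(\nu^2+\tau^2)^2}\,m_X(d\tau)=q(\nu)^2-2\nu q(\nu)q'(\nu).
\]
The variable $X_t^-$ is $\mathcal F_t$-measurable and vanishes for $t\le0$. For $t\ge0$,
\[
E[X_t^+\mid\mathcal F_t]=\frac\nu{\nu+\kappa}\,e^{-\kappa t}\cA_{\nu+\kappa}X_t .
\]
By the Cauchy-Schwarz inequality, $q-2\nu q'\le\tn{\cA_{\nu+\kappa}X}\le2\cN(X)\ell(\nu)$. In other words $(q/\sqrt\nu)'\ge-\cN(X)\ell(\nu)\nu^{-3/2}$. Integrating from $\nu$ to $1/2$,
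\[
q(\nu)\le\sqrt{2\nu}\,\tn X+\cN(X)\sqrt\nu\int_\nu^\infty\ell(r)r^{-3/2}dr\le C\cN(X)\ell(\nu).
\]
\end{proof}

\begin{proposition}\label{linear}
Let $W$ solve (\ref{eq W}), with $\tn Z+\tn Y<\infty$. Put $\mathsf I^2=N^{-1}E\|W_0\|_{(\kappa)}^2$ and $\mathsf m^2=N^{-1}E|\xi_0|$. Then, for $\mu_L\le\mu\le1$,
\begin{align}
\tn W&\le\mathsf I+C\mathsf m+\tn Z+\kappa_0^{-1/2}\tn Y,\label{crude}\\
\tn W_\mu&\le\mathsf I+C\mathsf m\,\mu^{1/4}+C\bigl(\cN(Z)+\kappa_0^{-1/2}\cN(Y)\bigr)\ell(\mu).\label{fine}
\end{align}
\end{proposition}

\begin{proof}
In mild form, $W_t=e^{t\Delta}W_0+W_t^M+W_t^Z+W_t^Y$, where the last three terms are the convolutions of the heat semigroup with $dM$, $\nabla^2\!:\!Z$ and $\mathcal BY$. A direct computation gives $\tn{e^{t\Delta}W_0}^2=\mathsf I^2/2$. By It\^o's isometry, (\ref{QV}) and (\ref{mass}),
\[
\kappa\int_0^\infty e^{-2\kappa t}E|\hat W_t^M(p)|^2dt\le|\hat\chi(p)|^2\,\kappa\int_0^\infty e^{-2\kappa t}E|\xi_t|\,dt\le N\mathsf m^2|\hat\chi(p)|^2 .
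\]
Hence $\tn{W^M}\le\mathsf m\|\chi\|$, and $\tn{W^M}_\mu\le\mathsf m\|\chi\|_{(\mu)}\le C\mathsf m\mu^{1/4}$ by (\ref{u2}).

The maps $\tilde Z\mapsto\tilde W^Z$ and $\tilde Y\mapsto\tilde W^Y$ are Fourier multipliers in space and time. The squares of their moduli are at most
\[
\frac{|p|^4}{(\kappa+|p|^2)^2+\tau^2}\qquad\text{and}\qquad\frac1{\kappa_0}\,\frac{\kappa(\kappa+|p|^2)}{(\kappa+|p|^2)^2+\tau^2}.
\]
This proves (\ref{crude}). After multiplication by $\mu/(\mu+|p|^2)$, the first expression is at most $\min(1,\mu/|\tau|)$. The second is at most $\kappa_0^{-1}\min(1,\mu/|\tau|)$, because $\kappa\le\mu$. Now
\[
\min(1,\mu/|\tau|)\le2\mu\int_\mu^\infty\frac{d\nu}{\nu^2+\tau^2}.
\]
So, by Lemma \ref{averages}, for $X=Z$ and for $X=Y$,
\[
\int\min(1,\mu/|\tau|)\,m_X(d\tau)\le2\mu\int_\mu^\infty\frac{q_X(\nu)^2}{\nu^2}\,d\nu\le C\cN(X)^2\ell(\mu)^2 .
\]
This proves (\ref{fine}).
\end{proof}

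\section{Steady states}

\begin{proof}[Proof of Theorem \ref{Thm steady}]
\textbf{Step 1.} We bound the density fluctuations under $\pi_{n,L}$. Run the conservative system from this law, and let $\rho=n/N$ and $W_t=h_t-\rho$. Then (\ref{eq W}) holds with $Y=0$ and with $Z_t$ equal to $\mathbf s(\xi_t)$ minus its spatial mean. Since $\int W_0=0$, we have $\mathsf I\to0$ as $\kappa_0\to0$, for fixed $n$ and $L$. Choose $\kappa_0$ so small that $\mathsf I\le\mu_L^{1/4}$, and take $\epsilon=0$.

By (\ref{field}), $\tn Z\le C\alpha(\tn W+\rho)$. For small $\alpha$, (\ref{crude}) gives $\tn W\le C(1+\rho)$. The field $\cA_\mu Z_t$ is $U_\mu\mathbf s(\xi_t)$ minus its spatial mean. Its norm is at most the distance from $U_\mu\mathbf s(\xi_t)$ to any constant, in particular to $\mathcal P_\mu^{\mathsf s}(\rho)$. Let $\mathsf Q=\sup_{\mu_L\le\mu\le1}\mu^{-1/4}\tn W_\mu$, which is finite. By (\ref{compare}),
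\[
\cN(Z)\le C\alpha(\mathsf Q+1+\rho).
\]
Now (\ref{fine}) gives $\mathsf Q\le C(1+\rho)+C\alpha\mathsf Q$. For small $\alpha$ we conclude that $\mathsf Q\le C(1+\rho)$.

Let $f$ be any local observable. By stationarity and translation invariance, $\pi_{n,L}(f)=N^{-1}E\int U_\mu\mathbf f(\xi_0)\,dx$. A stationary process satisfies $\tn X^2=(2N)^{-1}E\|X_0\|^2$. Using (\ref{compare}) once more, we find
\begin{equation}
|\pi_{n,L}(f)-\varphi^f_{\mu,L}(\rho)|\le C[f](1+\rho)\mu^{1/4},\qquad\mu_L\le\mu\le1 .\label{steady 1}
\end{equation}
By (\ref{Lip}), $\varphi^f_{\mu,L}$ has Lipschitz constant at most $C[f]$. Every $\rho\ge0$ is within $1/N$ of some $n/N$. Hence, for all $\rho\ge0$,
\begin{equation}
|\varphi^f_{\mu,L}(\rho)-\varphi^f_{\mu',L}(\rho)|\le C[f](1+\rho)\mu^{1/4},\qquad\mu_L\le\mu'\le\mu\le1 .\label{steady 2}
\end{equation}

\textbf{Step 2.} We compare two tori. Let $L\le L'$ and $\mu_L\le\mu\le1$. On either torus, restrict the Poisson process to $B(0,L/8)$. By (\ref{Poisson}) and (\ref{local}), this changes the expectation of $U_\mu f$ by at most
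\[
C[f]\rho\int_{\{y\in\R^d:|y|>L/8\}}e^{-\eta\sqrt\mu|y|}dy .
\]
Start both systems from the same restricted configuration, with $n_0$ particles, and use the same Brownian motions. They agree until some particle leaves $B(0,L/4)$. Since $|b_i|\le1$, the probability that this happens before time $L/16$ is at most $Cn_0e^{-L/C}$, given the initial state. Times after $L/16$ have total weight $e^{-\mu L/16}$ in $U_\mu$. Moreover $|f|\le[f]n_0$, $En_0^2\le C(1+\rho)^2L^{2d}$ and $\mu\ge L^{-1/2}$. Therefore
\begin{equation}
|\varphi^f_{\mu,L}(\rho)-\varphi^f_{\mu,L'}(\rho)|\le C[f](1+\rho)^2L^{-1}.\label{steady 3}
\end{equation}

\textbf{Step 3.} Combine (\ref{steady 3}) with (\ref{steady 2}) on $\T_{L'}$. This gives
\[
|\varphi^f_{\mu,L}(\rho)-\varphi^f_{\mu_{L'},L'}(\rho)|\le C[f](1+\rho)^2\mu^{1/4}.
\]
Taking $\mu=\mu_L$, we see that $\varphi^f_{\mu_L,L}(\rho)$ has a limit $\langle f\rangle_\rho$ as $L\to\infty$. The limit inherits the Lipschitz bound and vanishes at $\rho=0$. Letting $L'\to\infty$,
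\begin{equation}
|\varphi^f_{\mu,L}(\rho)-\langle f\rangle_\rho|\le C[f](1+\rho)^2\mu^{1/4},\qquad\mu_L\le\mu\le1 .\label{steady 4}
\end{equation}
The theorem follows from (\ref{steady 1}) and (\ref{steady 4}) with $\mu=\mu_L$.
\end{proof}

\section{Passage to the limit}

\subsection{Replacement of local observables}

We return to the full system, under the assumptions of Theorem \ref{Thm main}. Let $w_t(x)=u(t/L^2,x/L)$ be the solution of (\ref{PDE}) in microscopic variables. Take $\kappa_0=C_*(1+\Lambda^2)$, where $C_*$ is a large constant depending only on $d$, and take $\epsilon=\epsilon_N$. By Lemma \ref{lemma PDE} below,
\begin{equation}
\tn{(1+w)^2}\le C',\qquad\tn{\nabla w}\le C'/L.\label{w bounds}
\end{equation}
For a local observable $f$, put
\[
X_t^f=\mathbf f(\xi_t)-\chi\ast\langle f\rangle_{w_t}.
\]
Then $W_t=h_t-\chi\ast w_t$ solves (\ref{eq W}) with $Z=X^{\mathsf s}$ and $Y=(X^{\mathsf j},X^{\mathsf g})$.

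By scaling, $\mathsf I\le\sqrt{\kappa_0}\,\epsilon_N$. The zero Fourier mode in $\epsilon_N$ gives $E|\xi_0|^2\le C'N^2$. Hence $\mathsf m\le C'$, and $\tn W<\infty$ by (\ref{mass}). By (\ref{field}) and Theorem \ref{Thm steady}, $\tn{X^f}\le C[f](\tn W+\tn w)$. For small $\alpha$ and large $C_*$, we can absorb the terms containing $\tn W$ in (\ref{crude}). This yields
\begin{equation}
\tn W+\tn h\le C',\qquad\tn{X^f}\le C'[f].\label{a priori}
\end{equation}

\begin{lemma}\label{replacement}
For each local observable $f$ and $\mu_L\le\mu\le1$,
\[
\tn{\cA_\mu X^f}\le C[f]\,\tn W_\mu+C'[f]\,\mu^{1/4}.
\]
\end{lemma}

\begin{proof}
We pass from $\cA_\mu\mathbf f(\xi)$ to $\cA_\mu(\chi\ast\langle f\rangle_w)$ through the fields
\[
U_\mu\mathbf f(\xi),\qquad\mathcal P_\mu^f(w),\qquad\varphi_{\mu,L}^f(w),\qquad\langle f\rangle_w ,
\]
and bound the five differences. Note that $L^{-1}\le\mu^{d+1}$.

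The generator of the full system is $\cL+\mathcal R$, where
\[
\mathcal RG(\xi)=L^{-1}\sum_iv_i\cdot\nabla_iG(\xi)+L^{-2}\sum_i\bigl(\lambda_i^+D_{x_i}G(\xi)-\lambda_i^-D_{x_i}G(\xi-x_i)\bigr).
\]
The function $G=U_\mu f$ solves $(\mu-\cL)G=\mu f$ and belongs to $W^{2,q}(\T_L^n)$ for all $n$ and all $q<\infty$. So It\^o's formula applies to $e^{-\mu t}G(\xi_t)$, and it gives
\[
\cA_\mu\mathbf f(\xi)-U_\mu\mathbf f(\xi)=\mu^{-1}\cA_\mu\bigl(\mathcal RU_\mu\mathbf f(\xi)\bigr).
\]
By (\ref{local}), $|\mathcal RG(\xi)|\le C\Lambda[f]L^{-1}\sum_ie^{-\eta\sqrt\mu|x_i|}$. By (\ref{u1}), (\ref{A bounded}) and (\ref{a priori}), the first difference has norm at most $C'[f]L^{-1}\mu^{-1-d/2}\le C'[f]\mu^{1/2}$.

The second difference has norm at most $C[f]\tn W_\mu+C'[f]\mu^{1/4}$, by (\ref{compare}) and (\ref{a priori}).

For the third, (\ref{Poisson}) and (\ref{local}) give
\[
\bigl|\mathcal P_\mu^f(w_t)(x)-\varphi_{\mu,L}^f(w_t(x))\bigr|\le C[f]\int e^{-\eta\sqrt\mu|y|}\,|w_t(x+y)-w_t(x)|\,dy .
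\]
Its norm is therefore at most $C[f]\mu^{-(d+1)/2}\tn{\nabla w}\le C'[f]\mu$.

The fourth has norm at most $C'[f]\mu^{1/4}$, by (\ref{steady 4}) and (\ref{w bounds}).

For the fifth, note that $\|g-\chi\ast g\|\le\|\nabla g\|$ for any $g\in H^1$. Equation (\ref{PDE}) gives $\|\partial_t(\chi\ast w_t)\|\le C'(\|\nabla w_t\|+L^{-1}\|w_t\|)$. Hence $\tn{w_{\cdot+r}-w}\le C'e^{\kappa r}(1+r)/L$. Since $\rho\mapsto\langle f\rangle_\rho$ is Lipschitz, the fifth difference has norm at most $C'[f]\mu^{-1}L^{-1}\le C'[f]\mu$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{Thm main}]
\textbf{Step 1.} Let $\mathsf Q=\sup_{\mu_L\le\mu\le1}\tn W_\mu/\ell(\mu)$, which is finite. By Lemma \ref{replacement} and (\ref{a priori}), $\cN(X^f)\le C[f]\mathsf Q+C'[f]$. Inserting this in (\ref{fine}), we get
\[
\mathsf Q\le C'+C\bigl(\alpha+\Lambda\kappa_0^{-1/2}\bigr)\mathsf Q ,
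\]
where $C$ depends only on $d$. We make the final choice of $\alpha_0$ and $C_*$ so that the coefficient of $\mathsf Q$ on the right is at most $1/2$. With $e_N=\ell(\mu_L)=N^{-\gamma}+\epsilon_N$, and using Lemma \ref{averages}, we obtain
\begin{equation}
\tn W_{\mu_L}\le C'e_N,\qquad q_{X^f}(\mu_L)\le C'[f]\,e_N .\label{final}
\end{equation}

\textbf{Step 2.} We prove (ii). Let $X=X^f$, $\nu=\mu_L$ and $\phi_L(t,x)=\phi(t/L^2,x/L)$. In the notation of Lemma \ref{averages}, $\tilde X=X^-+\nu^{-1}\partial_tX^-$. Therefore
\[
\frac1{NL^2}\int\langle X_t,\phi_L(t)\rangle\,dt=\frac1{NL^2}\int\bigl\langle X_t^-,(1-\nu^{-1}\partial_t)(e^{\kappa t}\phi_L(t))\bigr\rangle\,dt .
\]
Since $\nu L^2\ge1$, the expected absolute value of the right side is at most $C'q_X(\nu)$. Removing the convolution with $\chi$ from $X^f$ costs $C'/L$. Now (ii) follows from (\ref{final}).

\textbf{Step 3.} We prove (i), in macroscopic variables. Let $E_t^N=S_t^N-u_t$ and $H=H^{-k-2}(\T_1)$. The Fourier modes of $E^N$ of frequency at most $L$ are controlled by (\ref{final}), because $\hat\chi\ge1/2$ on the unit ball and $\mu_L\ge L^{-2}$. Every Fourier coefficient is bounded by the total mass of $S^N_t+u_t$, so the other modes contribute $O(L^{-2})$ to $E\|E^N_t\|_H^2$, by (\ref{mass}). Thus
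\[
E\int_0^{T+1}\|E_t^N\|_H^2\,dt\le C'e_N^2 .
\]
We have $H^{k+2}\subset C^2$, and $\sum_j|K_{ij}|\le\alpha$ by (A2). By It\^o's formula and (\ref{virial}), the drift of $E^N$ has $H$-norm at most $C'(1+S_t^N(\T_1))$. By Doob's inequality, its martingale part $M^N$ satisfies $E\sup_{t\le T+1}\|M_t^N\|_H^2\le C'/N$. Compare $E_t^N$ with its average over $[t,t+r]$, for $0<r\le1$. Using (\ref{mass}),
\[
E\sup_{t\le T}\|E_t^N\|_H\le C'\bigl(r^{-1/2}e_N+r+N^{-1/2}\bigr).
\]
The choice $r=\min(1,e_N^{2/3})$ gives (i).

\textbf{Step 4.} Finally,
\[
\|\vartheta_N\ast E_t^N\|_\infty\le\|\vartheta_N\|_{H^{k+2}}\|E_t^N\|_H\le C'N^{\beta'(\frac{k+2}d+\frac12)}\|E_t^N\|_H .
\]
Moreover $\vartheta_N\ast u\to u$ uniformly on $[0,T]\times\T_1$, since $u$ is continuous. So (iii) follows from (i), with $\beta_0=\frac{2\gamma}3\bigl(\frac{k+2}d+\frac12\bigr)^{-1}$.
\end{proof}

\subsection{Auxiliary results}

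A weak solution of (\ref{PDE}) is a nonnegative function, square integrable on $(0,T)\times\T_1$ for every $T$, which satisfies the equation and the initial condition in the sense of distributions. The next lemma uses only the Lipschitz bounds of Theorem \ref{Thm steady}.

\begin{lemma}\label{lemma PDE}
Let $u_0\ge0$ be H\"older continuous. Equation (\ref{PDE}) has a unique weak solution. It is continuous on $[0,\infty)\times\T_1$ and satisfies $0\le u_t\le e^{C\Lambda t}\|u_0\|_\infty$. If $C_*$ is large, then $\int_0^\infty e^{-2\kappa_0t}\|\nabla u_t\|_{L^2}^2dt<\infty$.
\end{lemma}

\begin{proof}
Put $\Psi(\rho)=\Phi(\rho)-\rho I$, and extend $\Psi,J,R$ by zero to $\rho<0$. Given $\bar u$, let $u$ solve
\[
\partial_tu=\Delta u+\nabla^2\!:\!\Psi(\bar u)-\operatorname{div}J(\bar u)+R(\bar u),\qquad u|_{t=0}=u_0 .
\]
Use the multiplier bounds from the proof of Proposition \ref{linear}, with $L=1$. They show that $\bar u\mapsto u$ has Lipschitz constant $C(\alpha+\Lambda\kappa_0^{-1/2})\le1/2$ in $L^2(e^{-2\kappa_0t}dt\,dx)$. This gives a fixed point. The same bound holds on each finite time interval, which gives uniqueness.

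The same argument shows that the fixed point is a Lipschitz function of $u_0\in H^{-1}$. Comparing $u$ with its translates, and using $\|u_0(\cdot+z)-u_0\|_{H^{-1}}\le|z|\|u_0\|_{L^2}$, we get the bound on $\nabla u$. Consequently $u$ is an energy solution of the linear equation
\[
\partial_tu=\operatorname{div}\bigl((I+\Psi'(u))\nabla u\bigr)-J'(u)\cdot\nabla u+cu,\qquad|c|=|R(u)/u|\le C\Lambda .
\]
This equation is uniformly parabolic, with bounded measurable coefficients. The weak maximum principle gives the two-sided bound on $u$. By the De Giorgi-Nash theorem, a bounded solution of such an equation with H\"older initial datum is H\"older continuous up to $t=0$. For both facts see \cite{LSU}, Chapter III.
\end{proof}

\section{Appendix}

We verify the assumptions in concrete cases.

\medskip\noindent\textbf{Forces.} Let $\mathsf k\in C_c^\infty(B(0,1/8);\R^d)$ be any odd function, and let $\chi_1\in C_c^\infty(B(0,1/8))$ be a probability density. Let $\theta_1\in C_c^\infty(B(0,3/4))$ take values in $[0,1]$ and be equal to $1$ on $B(0,1/2)$. Define
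\[
K(x,x',\xi)=\mathsf k(x-x')\int\chi_1\Bigl(\frac{x+x'}2-z\Bigr)\,\mathsf w\bigl((\theta_1\ast\xi)(z)\bigr)\,dz ,
\]
where the smooth function $\mathsf w$ describes the effect of crowding and satisfies
\[
(1+t)|\mathsf w(t)|+(1+t)^2\sum_{m=1}^{k}|\mathsf w^{(m)}(t)|\le\alpha'\qquad(t\ge0).
\]
Condition (A1) is clear. In the first sum of (A2), only the $n$ particles of $B(y,1/8)$ contribute. The derivatives fall on $\mathsf k$ and $\chi_1$, and the argument of $\mathsf w$ is at least $n-1$. So this sum is $O(\alpha')$.

For the second sum, fix $z\in B(y,3/4)$ and let $n$ be the number of particles in $B(z,3/16)$. At most $n(n-1)$ pairs contribute. The argument of $\mathsf w$ is at least $n-2$, so each pair contributes $O(\alpha'(n-1)^{-2})$. Integrating in $z$, we see that (A2) holds with $\alpha=O(\alpha')$.

One may take $\mathsf w(t)$ proportional to $(1+t)^{-1}$, so that a cell shares a bounded force among its neighbours. One may also take $\mathsf w$ constant up to a given level and zero beyond twice that level. If $\mathsf w(0)\ne0$ and $\mathsf k$ is not a gradient, already the system of two particles has no reversible measure. An example in the plane is $\mathsf k(x)=a(|x|)x+c(|x|)x^\perp$ with $c\not\equiv0$.

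\medskip
\begin{proof}[Proof of Corollary \ref{cor}]
In microscopic units, (\ref{rate}) with $\beta=1$ is
\[
\lambda^+(x,\xi)=\bigl(1-\theta(0)-(\theta\ast\xi)(x)\bigr)^+,
\]
and $K$, $v$, $\lambda^-$ vanish. Choose $c,r>0$ with $\theta\ge c$ on $B(0,r)$. A set of diameter less than $r$ contains at most $1/c$ particles with a positive birth rate. Hence the number of such particles in a unit ball is bounded. An extra particle changes the rates of these particles only, each by at most $1$. So (A3) holds.

Under $\pi_{n,L}$ the particles are independent and uniform. The Poisson limit theorem applied to (\ref{coefficients}) gives the formula for $R$. Considering the event that $\Pi_\rho$ has no point in $B(0,1)$, we get $R(\rho)\ge(1-\theta(0))\rho\,e^{-\rho|B(0,1)|}>0$.
\end{proof}

\end{document}
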